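\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Squarefull Numbers in All Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every interval $(x, x + x^{1/2+\theta}]$ contains asymptotically $\frac{\zeta(3/2)}{2\zeta(3)} x^\theta$ squarefull numbers when $(3-\sqrt{3})/12 = 0.1056\ldots < \theta < 1/2$. The previous range, obtained by Trifonov in 2002, was $\theta > 19/154 = 0.1233\ldots$. The proof rests on a general bound for the number of integer points close to a smooth curve. It also shows that there are $O(n^{1/6+\epsilon})$ squarefull numbers between $n^2$ and $(n+1)^2$.
\end{abstract}

\section{Introduction and Main Results}

A positive integer is called {\it squarefull} if it is divisible by the square of each of its prime factors. Such an integer has exactly one representation $a^2 b^3$ with $a, b \ge 1$ and $b$ squarefree. So the counting function of the squarefull numbers is
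\begin{equation} \label{Q}
Q(x) = \sum_{a^2 b^3 \le x} \mu^2(b).
\end{equation}
By a theorem of Bateman and Grosswald \cite{BG},
\[
Q(x) = \frac{\zeta(3/2)}{\zeta(3)} x^{1/2} + \frac{\zeta(2/3)}{\zeta(2)} x^{1/3} + o(x^{1/6}).
\]
It follows that
\begin{equation} \label{short}
Q\bigl(x + x^{1/2+\theta}\bigr) - Q(x) \sim \frac{\zeta(3/2)}{2\zeta(3)} x^\theta
\end{equation}
for $1/6 \le \theta < 1/2$. One expects \eqref{short} to hold for every fixed $0 < \theta < 1/2$. It has been proved for $\theta$ above each of the following values; the survey \cite{FGT} describes the methods.
\begin{center}
\begin{tabular}{lll}
Shiu \cite{Sh} & 1984 & $0.1526$ \\
Heath-Brown \cite{HB1} & 1991 & $0.1318\ldots$ \\
Liu \cite{L} & 1993 & $14/107 = 0.1308\ldots$ \\
Filaseta and Trifonov \cite{FT} & 1994 & $5/39 = 0.1282\ldots$ \\
Huxley and Trifonov \cite{HT} & 1996 & $1/8 = 0.125$ \\
Trifonov \cite{T} & 2002 & $19/154 = 0.1233\ldots$
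\end{tabular}
\end{center}
More recently, Chan \cite{C1, C2} studied the variance of these counts and deduced that \eqref{short} holds for {\it almost all} $x$ for every $0 < \theta < 1/2$. For {\it all} $x$, Trifonov's exponent has remained the best known.

\bigskip

We return to the question for all $x$. As in \cite{C1}, we measure the length of an interval by the increment $H$ of $\sqrt{x}$.

\begin{thm} \label{thm1}
Let $\epsilon > 0$, $x \ge 2$ and $0 \le \theta \le 1/8$. With $H = x^\theta$ and $y = 2\sqrt{x} H + H^2$,
\[
Q(x+y) - Q(x) = \frac{\zeta(3/2)}{\zeta(3)} H + O_\epsilon \bigl( x^{\frac{1}{12 - 24\theta} + \epsilon} \bigr).
\]
\end{thm}
In this range, $\frac{1}{12-24\theta} < \theta$ precisely when $\theta > (3 - \sqrt{3})/12$. This leads to our main result.

\begin{cor} \label{cor1}
For any fixed $\theta$ with $\frac{3-\sqrt{3}}{12} = 0.10566\ldots < \theta < \frac12$, there is $\delta > 0$ such that
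\[
Q\bigl(x + x^{1/2+\theta}\bigr) - Q(x) = \frac{\zeta(3/2)}{2\zeta(3)} x^\theta \bigl(1 + O_\theta(x^{-\delta})\bigr) \; \; \text{ for all } x \ge 2.
\]
\end{cor}
The case $\theta = 0$, $x = n^2$ of Theorem \ref{thm1} gives the following.

\begin{cor} \label{cor2}
There are $O_\epsilon(n^{1/6+\epsilon})$ squarefull numbers between $n^2$ and $(n+1)^2$.
\end{cor}
Trifonov's theorem gives $O_\epsilon(n^{19/77+\epsilon})$ here. Erd\H{o}s \cite{E} suspected that the count is at most a power of $\log n$, and Narumi and Tachiya \cite{NT} showed that it is $\gg \log n / \log\log n$ infinitely often.

\bigskip

Theorem \ref{thm1} comes from an estimate for integer points near a curve. Given $\alpha, \beta > 0$, give the monomial $a^i b^j$ the {\it weight} $\alpha i + \beta j$. List all monomials as $M_0 = 1, M_1, M_2, \ldots$ so that their weights $w_0 = 0, w_1, w_2, \ldots$ are non-decreasing. Ties may be broken in any way. For a function $f \in C^\infty[1,2]$, put $\phi_k(t) = M_k(f(t), t)$, and let $W_k$ be the Wronskian of $\phi_0, \ldots, \phi_k$.

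\begin{thm} \label{thm2}
Let $f \in C^\infty[1,2]$ be real-valued, $C \ge 1$, $\alpha, \beta, v \in [1/C, C]$ and $\kappa \ge \alpha\beta/v$. Suppose that, for every $k \ge 1$ with $w_k < v$, the Wronskian $W_k$ has no zero on $[1,2]$ and at least one of the following holds:
\begin{itemize}
\item[{\rm (A)}] $\displaystyle \frac{\alpha\beta}{w_k} - \frac{v - w_k}{k} \le \kappa$;
\item[{\rm (B)}] $k \ge 2$, \; $w_{k-1} + w_k \ge (2k-1)\kappa$ \; and \; $2k w_k \ge v$.
\end{itemize}
Then, for $X \ge 2$ and $\epsilon > 0$, the number of $(a,b) \in \mathbb{Z}^2$ with
\begin{equation} \label{strip}
X^\beta \le b < 2X^\beta \; \; \text{ and } \; \; \bigl| a - X^\alpha f(b/X^\beta) \bigr| \le X^{\alpha - v}
\end{equation}
is $O_{f,C,\epsilon}(X^{\kappa+\epsilon})$.
\end{thm}
Note that (A) follows from the simpler condition
\begin{equation} \label{Aprime}
v w_k \ge k \alpha\beta,
\end{equation}
because the left side of (A) is then at most $\frac{\alpha\beta}{w_k} - \frac{(v-w_k)\alpha\beta}{v w_k} = \frac{\alpha\beta}{v}$.

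For squarefull numbers we have $2\alpha + 3\beta = 1$ and $v = 1/2 - \theta$. Hence $\alpha\beta \le 1/24$, which explains the exponent in Theorem \ref{thm1}. The worst case is $a \asymp x^{1/4}$, $b \asymp x^{1/6}$. Any extension of Corollary \ref{cor1} towards the expected range $\theta > 0$, which remains open, will have to deal with this case. The following special case shows that Theorem \ref{thm2} can be sharp.

\begin{cor} \label{cor3}
Let $f \in C^\infty[1,2]$ with $f''$ nowhere zero, let $1/2 \le \tau \le 1$ and $X \ge 2$. The number of $(a,b) \in \mathbb{Z}^2$ with $X \le b < 2X$ and $|a - X f(b/X)| \le X^{-\tau}$ is $O_{f,\epsilon}(X^{1/(1+\tau)+\epsilon})$.
\end{cor}
For $\tau = 1$ the exponent is $1/2$. It is attained by $f(t) = t^2$ when $X$ is a square, and it is the exponent that Bombieri and Pila \cite{BP} obtained for points lying exactly on the curve.

\bigskip

Our proof of Theorem \ref{thm2} uses auxiliary polynomials of large degree, as in \cite{BP}. Their use for points near a curve is due to Huxley \cite{Hu} and to Heath-Brown \cite{HB3, HB4}; see also Reuss \cite{R}. Related constructions underlie the algorithms of Stehl\'e \cite{St} and of Brisebarre and Hanrot \cite{BH}. The difficulty is that an auxiliary curve may itself contain many integer points. The algorithms avoid it by a heuristic assumption that two auxiliary polynomials are coprime. We deal with it by letting the lengths of the arcs vary, and showing that a curve with many integer points must account for a correspondingly long arc.

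To make this precise, take $f, C, \alpha, \beta, v$ as in Theorem \ref{thm2}. Fix $0 < \eta < 1/(2C^3)$ and let $X$ be large in terms of $f, C, \eta$. Choose
\[
m_- \in [\eta, 2\eta] \; \; \text{ and } \; \; m_+ \in [\alpha\beta/v + \eta, \; \alpha\beta/v + 2\eta]
\]
so that $X^{m_-}$ and $X^{m_+}$ are powers of $2$. An interval $I$ obtained from $[1,2)$ by repeated bisection is {\it admissible} if its length is $|I| = X^{-m}$ with $m_- \le m \le m_+$. It is {\it initial} if $m = m_-$. For admissible $I$, let $g$ be the Taylor polynomial of $f$ of degree $\lceil C/\eta \rceil$ at the left endpoint of the initial interval containing $I$. Then $|f - g| \le X^{-v}$ on $I$. Hence the region
\[
R_I := \bigl\{ \bigl( X^\alpha (g(t) + u), \, X^\beta t \bigr) : t \in I, \; |u| \le 2X^{-v} \bigr\}
\]
contains all real solutions of \eqref{strip} with $b/X^\beta \in I$. For a real polynomial $P = \sum c_{ij} a^i b^j$, define
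\[
\|P\| := \max_{i,j} |c_{ij}| X^{\alpha i + \beta j} \; \; \text{ and } \; \; |P|_I := \sup_{R_I} |P|.
\]
If $P$ has integer coefficients and $|P|_I < 1$, then $P$ vanishes at every integer point of $R_I$.

\begin{prop} \label{prop1}
There is $D_0 = D_0(C, \eta)$ such that, for every admissible $I$ of length $X^{-m_+}$, some irreducible $F \in \mathbb{Z}[a,b]$ of degree at most $D_0$ has $|F|_I < 1$.
\end{prop}

\begin{prop} \label{prop2}
Let $I$ be admissible of length $X^{-m}$, and let $F \in \mathbb{Z}[a,b]$ be irreducible of degree at most $D_0$ with $|F|_I < 1$. Define $h$ and $h^*$ by $\|F\| = X^h$ and $\|F\| / |F|_I = X^{h^*}$. Then the number of integer points in $R_I$ is
\[
\ll X^\eta + X^{\alpha\beta/h - (1-\eta) m v / h^*}.
\]
\end{prop}
Proposition \ref{prop1} is a box-principle version of the approximate determinant method of \cite{HB3}. Proposition \ref{prop2} is the main new ingredient. Its proof uses congruence classes as in Heath-Brown \cite{HB2}, and gains from the height of $F$ in the spirit of Ellenberg and Venkatesh \cite{EV} and Walsh \cite{W}. The saving $mv/h^*$ comes from considering all powers of $F$ together. We apply it to the longest arcs on which some $F$ is small. There $h^*$ is essentially $h$, and for $h \ge v$ the bound is at most proportional to the length of the arc. Conditions (A) and (B) take care of the curves with $h < v$.

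\bigskip

Section 2 collects some lemmas. We prove Proposition \ref{prop1} in Section 3 and Proposition \ref{prop2} in Sections 4 to 6. Theorem \ref{thm2} is proved in Section 7, and Theorem \ref{thm1} and the remaining corollaries in Sections 8 and 9.

\bigskip

{\bf Notation.} We write $U \ll V$ or $U = O(V)$ if $|U| \le cV$ for some constant $c$, and $U \asymp V$ if $U \ll V \ll U$. In Sections 2 to 7, implied constants may depend on $f, C, \eta$ and on fixed bounds for the degrees of the polynomials involved. They never depend on $X, I, \alpha, \beta, v$ or $\kappa$. In an expression $X^{O(\eta)}$, the constant in the exponent depends only on $C$. An {\it irreducible} polynomial is a non-constant polynomial with coprime integer coefficients that is irreducible over $\mathbb{Q}$. We use B\'ezout's theorem in this form: if $F$ is irreducible and does not divide $P \in \mathbb{Q}[a,b]$, then $F$ and $P$ have at most $\deg F \cdot \deg P$ common zeros.

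\section{Some lemmas}

For $\nu \ge 0$ and $p, q > 0$, put
\[
S(\nu; p, q) := \sum_{i, j \ge 0} \max(0, \nu - pi - qj).
\]

\begin{lem} \label{lemS}
For $0 \le h \le \nu$, we have
\[
\frac{\nu^3}{6pq} \le S(\nu; p, q) \le \frac{(\nu + p + q)^3}{6pq} \; \; \text{ and } \; \; S(\nu; p, q) - S(\nu - h; p, q) \ge \frac{h(\nu - h)^2}{2pq}.
\]
\end{lem}

Proof: The summand is decreasing in $i$ and $j$, so the first two inequalities follow by comparison with an integral. For the third, each pair with $pi + qj \le \nu - h$ contributes $h$ to the difference. The number of such pairs is at least the area $(\nu-h)^2/(2pq)$ of the corresponding triangle.

\begin{lem} \label{lemcount}
Let $0 \le \nu \le \nu_0$ and $1 \le \lambda \le X$. The polynomials $P \in \mathbb{Z}[a,b]$ with $\|P\| \le \lambda X^\nu$ have degree at most $C(\nu+1)$, and their number is $\asymp_{\lambda, \nu_0} X^{S(\nu; \alpha, \beta)}$.
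\end{lem}

Proof: The coefficient of a monomial of weight $w$ can take $2\lfloor \lambda X^{\nu - w} \rfloor + 1 \asymp_\lambda \max(1, X^{\nu - w})$ values, and it must be zero if $w > \nu + 1$.

\begin{lem} \label{lemnorm}
Let $I$ be admissible of length $X^{-m}$. The following hold for real polynomials of degree at most $D$.
\begin{itemize}
\item[{\rm (i)}] $\|PG\| \asymp \|P\| \, \|G\|$ and $|PG|_I \asymp |P|_I |G|_I$.
\item[{\rm (ii)}] If $I$ is one half of an admissible interval $I'$, then $|P|_{I'} \ll |P|_I$.
\item[{\rm (iii)}] $\|P\| \ll X^{c} |P|_I$ for some $c = c(D, C, \eta)$.
\item[{\rm (iv)}] Let $\nu \ge 0$ and $\lambda \ge 1$. Suppose that all members of a set of polynomials satisfy $\|P\| \le \lambda X^\nu$, and that $|P - P'|_I \ge 1/\lambda$ for any two distinct members. Then the set has $O_\lambda(X^{S(\nu; m, v)})$ elements.
\end{itemize}
\end{lem}

Proof: Let $t_0$ be the left endpoint of $I$ and write
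\[
P\bigl( X^\alpha (g(t_0 + t) + u), \, X^\beta (t_0 + t) \bigr) = \sum_{i,j} p_{ij} t^i u^j.
\]
The map $(t,u) \mapsto (g(t_0+t) + u, \, t_0 + t)$ and its inverse are polynomial maps with bounded degrees and bounded coefficients. So the right side has bounded degree, and $\max |p_{ij}| \asymp \|P\|$. Rescale the rectangle $0 \le t < X^{-m}$, $|u| \le 2X^{-v}$ to a fixed rectangle. Since all norms on a finite-dimensional space are equivalent,
\begin{equation} \label{local}
|P|_I \asymp \max_{i,j} |p_{ij}| X^{-mi - vj}.
\end{equation}
For any fixed norm and polynomials of bounded degree, the norm of a product is comparable to the product of the norms. This follows from compactness of the unit sphere and the absence of zero divisors. After rescaling, it gives (i).

Parts (ii) and (iii) follow from \eqref{local}. For (ii), note that $I$ and $I'$ have the same $g$, and that $I'$ corresponds to values $|t| \le 2X^{-m}$.

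For (iv), each $p_{ij}$ lies in a range of length $O_\lambda(X^\nu)$. Cut this range into $O_\lambda(\max(1, X^{\nu - mi - vj}))$ pieces of length at most $c' X^{mi+vj}/\lambda$, where $c' > 0$ is a small constant. This gives $O_\lambda(X^{S(\nu;m,v)})$ boxes. By \eqref{local}, each box contains at most one member of the set.

\begin{lem} \label{lemp}
Let $F \in \mathbb{Z}[a,b]$, let $p$ be a prime, and let $Z_0$ be a set of integer zeros of $F$ that are all congruent modulo $p$. Suppose that one of $\partial F/\partial a$, $\partial F/\partial b$ is non-zero modulo $p$ at these points. Then, for each integer $n \ge 0$, the polynomials in $\mathbb{Z}[a,b]$ induce at most $p^{n(n+1)/2}$ different functions $Z_0 \to \mathbb{Z}/p^n\mathbb{Z}$.
\end{lem}

Proof: Let $(a_0, b_0) \in Z_0$ and suppose, by symmetry, that $p \nmid \frac{\partial F}{\partial a}(a_0, b_0)$. There is a power series $\Phi \in \mathbb{Z}_p[[T]]$ with $\Phi(0) = a_0$ and $F(\Phi(T), b_0 + T) = 0$. By the uniqueness in Hensel's lemma, $a = \Phi(b - b_0)$ for every $(a,b) \in Z_0$. So any $P \in \mathbb{Z}[a,b]$ agrees on $Z_0$ with a series $\sum_i e_i (b - b_0)^i$, where $e_i \in \mathbb{Z}_p$. As $p \mid b - b_0$, its values modulo $p^n$ are determined by the residues $e_i \bmod p^{n-i}$ for $0 \le i < n$.

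\begin{lem} \label{lemder}
Let $\phi$ be smooth on an interval $I$, and let $0 \le r \le k$. Then
\[
\sup_I |\phi^{(r)}| \ll_k |I|^{-r} \Bigl( \sup_I |\phi| + |I|^{k+1} \sup_I |\phi^{(k+1)}| \Bigr).
\]
\end{lem}

Proof: The Taylor polynomial of $\phi$ of degree $k$ at any point of $I$ is bounded on $I$ by the expression in parentheses. Rescale $I$ to $[0,1]$ and use equivalence of norms to bound the derivatives of this polynomial.

\section{Proof of Proposition \ref{prop1}}

We have $m_+ v \ge \alpha\beta + \eta/C$. By Lemma \ref{lemS}, we can therefore choose $\nu = \nu(C, \eta)$ so large that
\[
S(\nu; \alpha, \beta) \ge \frac{\nu^3}{6\alpha\beta} \ge \frac{(\nu + m_+ + v)^3}{6 m_+ v} + 1 \ge S(\nu; m_+, v) + 1.
\]
Put $D_0 = C(\nu+1)$ and let $\lambda$ be a large constant. Lemma \ref{lemcount} supplies $\gg X^{S(\nu; m_+, v) + 1}$ integer polynomials with $\|P\| \le X^\nu$. By Lemma \ref{lemnorm}(iv), two distinct ones among them satisfy $|P - P'|_I < 1/\lambda$ once $X$ is large.

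Write $P - P' = c F_1 \cdots F_r$, where $c$ is a non-zero integer and the $F_i$ are irreducible. Lemma \ref{lemnorm}(i) gives $|F_1|_I \cdots |F_r|_I \ll 1/\lambda$. If $\lambda$ is large enough, this forces $r \ge 1$ and $|F_i|_I < 1$ for some $i$.

\section{Proof of Proposition \ref{prop2}: Choice of a residue class}

Since $F$ is non-constant with integer coefficients, $h \ge 1/C$. Since $|F|_I < 1$, we have $h < h^*$. By Lemma \ref{lemnorm}(iii), $h^* \le c_0$ for some $c_0 = c_0(C, \eta)$. Put
\begin{equation} \label{sigma}
\sigma := \frac{(1-\eta) m v}{h^*} \; \; \text{ and } \; \; s := \max\Bigl( \eta, \, \frac{\alpha\beta}{h} - \sigma \Bigr).
\end{equation}
Each of $h, h^*, m, \sigma, s$ lies between two positive constants that depend only on $C$ and $\eta$.

Let $Z$ be the set of integer points in $R_I$. All of them are zeros of $F$, and we must show that $\# Z \ll X^s$. Let $K$ be a large constant, to be chosen in Section 6. We assume that $\# Z$ exceeds a sufficiently large multiple of $K X^s$, and derive a contradiction.

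Let $F'$ be a first partial derivative of $F$ that is not identically zero. By B\'ezout's theorem, $F'$ vanishes at no more than $D_0^2$ points of $Z$. At any other $z \in Z$, the integer $F'(z)$ is non-zero and $O(X^{c_0})$. So it has at most $c_0/\eta + 1$ prime factors exceeding $X^\eta$.

By Bertrand's postulate, there are $r := \lfloor c_0/\eta \rfloor + 2$ primes $p$ with $X^s < p \ll X^s$. For one of them, $p \nmid F'(z)$ for at least $(\# Z - D_0^2)/r$ points $z \in Z$. The coefficients of $F$ are coprime, so $F$ has at most $D_0 p$ zeros modulo $p$. Hence there is a set
\begin{equation} \label{Z0}
Z_0 \subset Z \; \; \text{ with } \; \; \# Z_0 > K
\end{equation}
to which Lemma \ref{lemp} applies with this prime $p$.

\section{Proof of Proposition \ref{prop2}: Separated polynomials}

We now produce many polynomials of moderate size which are well separated on $Z_0$.

\begin{lem} \label{lemsep}
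Let $0 \le n \le n_0$ be integers, and suppose that $K$ is large in terms of $n_0, C, \eta$. Then there is a set $\mathcal{G}_n$ of real polynomials of degree $O(n_0+1)$ such that
\begin{itemize}
\item[{\rm (i)}] $\|G\| \le X^{\sigma n + h}$ for all $G \in \mathcal{G}_n$;
\item[{\rm (ii)}] any two members of $\mathcal{G}_n$ differ by at least $1$ at some point of $Z_0$;
\item[{\rm (iii)}] $\# \mathcal{G}_n \gg_{n_0} X^{(\sigma n^2 - sn)/2}$.
\end{itemize}
\end{lem}

Proof: Put $\nu = (s + \sigma) n + h$ and consider the integer polynomials with $\|P\| \le X^\nu$. Suppose that two of them are congruent modulo $F$ in $\mathbb{Q}[a,b]$. By Gauss's lemma, their difference is $FU$ with $U \in \mathbb{Z}[a,b]$. By Lemma \ref{lemnorm}(i), $\|U\| \ll X^{\nu - h}$. So Lemma \ref{lemcount} shows that these polynomials meet
\[
\gg X^{S(\nu; \alpha, \beta) - S(\nu - h; \alpha, \beta)}
\]
classes modulo $F$. We have $s + \sigma \ge \alpha\beta/h$ by \eqref{sigma}. Thus, by Lemma \ref{lemS}, the exponent is at least
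\[
\frac{h (s+\sigma)^2 n^2}{2\alpha\beta} \ge \frac{(s + \sigma) n^2}{2}.
\]

Choose one such polynomial from each class. By Lemma \ref{lemp}, a proportion at least $p^{-n(n+1)/2} \gg X^{-sn(n+1)/2}$ of the chosen polynomials induce the same function $Z_0 \to \mathbb{Z}/p^n\mathbb{Z}$. Keep only these. Their number is $\gg X^{(\sigma n^2 - sn)/2}$.

The difference of any two of them is not divisible by $F$ and has degree at most $C(\nu+1)$. If $K \ge D_0 C (\nu+1)$, then \eqref{Z0} and B\'ezout's theorem show that this difference is non-zero at some point of $Z_0$. Its value there is a multiple of $p^n$, so it has absolute value at least $X^{sn}$. Dividing all the polynomials by $X^{sn}$ gives the required set.

\section{Finishing the proof of Proposition \ref{prop2}}

Put $F^* = F/|F|_I$, so that $|F^*|_I = 1$ and $\|F^*\| = X^{h^*}$. Let $L$ be a large integer, depending only on $C$ and $\eta$, and put
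\[
n_l := \lfloor (L - l) h^*/\sigma \rfloor \; \; \text{ for } \; \; 0 \le l \le L.
\]
These integers are bounded in terms of $L, C, \eta$. We choose $K$ so that Lemma \ref{lemsep} applies to all of them. Consider the polynomials
\begin{equation} \label{expansion}
P = \sum_{l=0}^{L} (F^*)^l G_l \; \; \text{ with } \; \; G_l \in \mathcal{G}_{n_l}.
\end{equation}
They have bounded degree. As $l h^* + \sigma n_l + h \le (L+1) h^*$, they satisfy $\|P\| \ll X^{(L+1)h^*}$.

Suppose that $P$ and $P'$ come from different choices $(G_l)$ and $(G_l')$, and let $l$ be the least index with $G_l \ne G_l'$. Then
\[
P - P' = (F^*)^l U \; \; \text{ with } \; \; U \equiv G_l - G_l' \pmod{F^*}.
\]
The polynomial $F^*$ vanishes on $Z_0$, and $Z_0 \subset R_I$. Hence $|U|_I \ge 1$ by Lemma \ref{lemsep}(ii). Lemma \ref{lemnorm}(i) now gives $|P - P'|_I \gg 1$.

So Lemma \ref{lemnorm}(iv) bounds the number of choices in \eqref{expansion} from above, while Lemma \ref{lemsep}(iii) bounds it from below. We get
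\begin{equation} \label{compare}
X^{E_1} \ll_L X^{E_2},
\end{equation}
where
\[
E_1 = \sum_{l=0}^{L} \frac{\sigma n_l^2 - s n_l}{2} = \frac{(h^*)^2 L^3}{6\sigma} + O(L^2) = \frac{(h^* L)^3}{6(1-\eta) m v} + O(L^2)
\]
and, by Lemma \ref{lemS},
\[
E_2 = S\bigl( (L+1) h^*; m, v \bigr) \le \frac{(h^* L)^3}{6 m v} + O(L^2).
\]
The constants in the terms $O(L^2)$ depend only on $C$ and $\eta$. We may therefore fix $L$ so that $E_1 - E_2 \ge 1$. Then \eqref{compare} is false for large $X$. This contradiction proves Proposition \ref{prop2}.

\section{Proof of Theorem \ref{thm2}}

We may assume that $X$ is large. It suffices to prove the bound $O(X^{\kappa + O(\eta)})$, since $\eta$ can be taken arbitrarily small.

Call an admissible interval $I$ {\it good} if $|F|_I < 1$ for some irreducible $F$ of degree at most $D_0$. By Proposition \ref{prop1}, the maximal good intervals partition $[1,2)$. For each of them, fix such a polynomial $F$, and define $m, h, h^*$ as in Proposition \ref{prop2}. We claim that the number of integer points in $R_I$ is
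\begin{equation} \label{perarc}
\ll X^{O(\eta)} \bigl( 1 + X^{(\alpha\beta - mv)/h} \bigr).
\end{equation}
If $I$ is initial, then $mv/h \le 2C^2\eta$, and \eqref{perarc} follows at once from Proposition \ref{prop2}. Otherwise $I$ is one half of an admissible interval $I'$ which is not good, so $|F|_{I'} \ge 1$. Then $1 \ll |F|_I < 1$ by Lemma \ref{lemnorm}(ii). Hence $h^* = h + O(1/\log X)$, and \eqref{perarc} again follows from Proposition \ref{prop2}.

There are at most $X^{m_+} \le X^{\kappa + 2\eta}$ maximal good intervals. So the term $1$ in \eqref{perarc} is acceptable, and so are the intervals with $mv \ge \alpha\beta$. It remains to show that
\begin{equation} \label{goal}
\sum_{I} X^{(\alpha\beta - mv)/h} \ll X^\kappa \log^2 X,
\end{equation}
where the sum is over the maximal good intervals with $mv < \alpha\beta$. These satisfy $m < \kappa$.

If $h \ge v$, then the summand is at most $X^{\alpha\beta/v - m} \le |I| X^\kappa$. The intervals are disjoint, so these terms contribute at most $X^\kappa$.

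\bigskip

Now suppose that $h < v$. Write $F = c_0 M_0 + \cdots + c_k M_k$ with integers $c_r$ and $c_k \ne 0$. Then $k \ge 1$ and $w_k \le h < v$, so the hypotheses of the theorem apply to $k$. The exponents of $M_0, \ldots, M_k$ are at most $C^2$. Thus only $O_C(1)$ lists $M_0, \ldots, M_k$ can occur, and we have $|W_r| \asymp 1$ on $[1,2]$ for $r \le k$, uniformly. Put
\[
\phi(t) := F(X^\alpha f(t), X^\beta t) = \sum_{r=0}^{k} c_r X^{w_r} \phi_r(t).
\]
On $I$ we have $|\phi| < 1$ and $\phi^{(k+1)} \ll X^h$. Lemma \ref{lemder} gives
\[
\phi^{(r)}(t) \ll X^{rm} \bigl( 1 + X^{h - (k+1)m} \bigr) \; \; \text{ for } t \in I \text{ and } 0 \le r \le k.
\]
Since $|W_k| \gg 1$, the numbers $c_r X^{w_r}$ are linear combinations of $\phi(t), \ldots, \phi^{(k)}(t)$ with bounded coefficients. Hence $X^h \ll X^{km} + X^{h-m}$. As $m \ge \eta$ and $X$ is large, we conclude that
\begin{equation} \label{wronsk}
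X^h \ll X^{km} \; \; \text{ and } \; \; \phi^{(r)}(t) \ll X^{rm} \; \; \text{ for } t \in I \text{ and } 0 \le r \le k.
\end{equation}

Suppose first that $k$ satisfies (A). By \eqref{wronsk}, $X^m \gg X^{w_k/k}$. Therefore
\[
X^{(\alpha\beta - mv)/h} \le X^{(\alpha\beta - mv)/w_k} = |I| \, X^{\frac{\alpha\beta}{w_k} - \frac{m(v - w_k)}{w_k}} \ll |I| \, X^{\frac{\alpha\beta}{w_k} - \frac{v - w_k}{k}} \le |I| \, X^\kappa.
\]
These intervals contribute $O(X^\kappa)$ to \eqref{goal}.

\bigskip

Suppose next that $k$ satisfies (B). We show that such intervals are rare. Fix $k$ and $m$, which can be done in $O(\log X)$ ways. Writing $W$ for the Wronskian, we have
\[
\frac{W(\phi_0, \ldots, \phi_{k-2}, \phi)}{W_{k-1}} = c_{k-1} X^{w_{k-1}} + c_k X^{w_k} \chi, \; \; \text{ where } \; \; \chi := \frac{W(\phi_0, \ldots, \phi_{k-2}, \phi_k)}{W_{k-1}}.
\]
The left side involves only derivatives of $\phi$ of order at most $k-1$. So \eqref{wronsk} gives
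\begin{equation} \label{rare}
c_{k-1} X^{w_{k-1}} + c_k X^{w_k} \chi(t) \ll X^{(k-1)m} \; \; \text{ for } t \in I.
\end{equation}
By Jacobi's identity for Wronskians, $\chi' = W_{k-2} W_k / W_{k-1}^2$. Thus $|\chi'| \gg 1$ on $[1,2]$. For given $c_{k-1}$ and $c_k$, the set of $t \in [1,2]$ satisfying \eqref{rare} therefore has measure $O(X^{(k-1)m - w_k}/|c_k|)$.

We have $1 \le |c_k| \le X^v$. Also $|c_{k-1}| \le X^{h - w_{k-1}}$ and $1 \le X^{h - w_{k-1}} \ll X^{km - w_{k-1}}$. Summing over $c_{k-1}$ and $c_k$, we find that the intervals in question have total length
\[
\ll X^{(2k-1)m - w_{k-1} - w_k} \log X \le X^{-(2k-1)(\kappa - m)} \log X
\]
by (B). Their number is $X^m$ times their total length. Again by (B), each of them contributes
\[
X^{(\alpha\beta - mv)/h} \le X^{(\kappa - m) v / w_k} \le X^{2k(\kappa - m)}
\]
to \eqref{goal}. The total for the given $k$ and $m$ is
\[
\ll X^{m - (2k-1)(\kappa - m) + 2k(\kappa - m)} \log X = X^\kappa \log X.
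\]
This proves \eqref{goal}, and hence Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}

Put
\[
v := \frac12 - \theta \in \Bigl[ \frac38, \frac12 \Bigr] \; \; \text{ and } \; \; \rho := \frac{1}{24 v} = \frac{1}{12 - 24\theta} \in \Bigl[ \frac{1}{12}, \frac19 \Bigr].
\]
We first check the numerical conditions of Theorem \ref{thm2}.

\begin{lem} \label{lemcheck}
Suppose that $2\alpha + 3\beta = 1$ and $\alpha, \beta \ge \rho$. Then $\rho \ge \alpha\beta/v$, and every $k \ge 1$ with $w_k < v$ satisfies {\rm (A)} or {\rm (B)} with $\kappa = \rho$.
\end{lem}

Proof: Let $u = \min(2\alpha, 3\beta) \le 1/2$. Then $\alpha\beta = u(1-u)/6 \le 1/24$, which gives the first claim. Write $w = w_k$, so that $w < v \le 1/2$. Say that a monomial {\it occurs} if it is one of $M_1, \ldots, M_k$. We have
\[
\alpha + 2\beta = \frac{1 + \beta}{2} > \frac12 \; \; \text{ and } \; \; 3\alpha + \beta = \frac{1 + 7\alpha}{3} > \frac12.
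\]
So, apart from powers of $a$ and powers of $b$, only $ab$ and $a^2 b$ can occur. Moreover, $a^2$ and $b^3$ cannot both occur, since their weights add up to $1$. The same is true of $b^2$ and $a^2 b$.

\medskip

{\it Case 1: $k \ge 7$.} If $a^2$ does not occur, then all the monomials that occur, other than $a$ and $ab$, are powers of $b$. Hence $w \ge 5\beta$ and $\alpha\beta/w \le \alpha/5 \le 3/40$, because $\beta \ge 1/12$ gives $\alpha \le 3/8$. If $a^2$ occurs, then at most three of the monomials that occur are not powers of $a$. Hence $w \ge 4\alpha$ and $\alpha\beta/w \le \beta/4 \le 1/12$. Either way $\alpha\beta/w \le \rho$, so (A) holds.

\medskip

{\it Case 2: $k \le 6$ and $w \ge u$.} As $u \le w < 1/2$, we have $\alpha\beta \le w(1-w)/6$. Therefore
\[
\frac{\alpha\beta}{w} - \frac{v - w}{k} \le \frac{1 - w}{6} - \frac{v - w}{6} = \frac{1 - v}{6} \le \frac{1}{24v},
\]
and (A) holds.

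\medskip

{\it Case 3: $w < u$.} Only $a$, $b$, $b^2$ and $ab$ can occur, so $k \le 4$.

If $ab$ occurs, then $vw > (\alpha + \beta)^2 \ge 4\alpha\beta$, and \eqref{Aprime} holds. If $k = 1$, or if the monomials that occur are $b$ and $b^2$, then $w \ge k\rho \ge k\alpha\beta/v$, and \eqref{Aprime} holds again.

If the monomials that occur are $a$ and $b$, then $k = 2$ and
\[
w_1 + w_2 = \alpha + \beta > \frac13 \ge 3\rho, \qquad 4w_2 \ge 2(\alpha + \beta) > v.
\]
So (B) holds.

The only remaining possibility is that they are $a$, $b$ and $b^2$, with $k = 3$. Then $2\beta < u \le 2\alpha$, so $M_1 = b$. Since $\rho \le 1/9$,
\[
w_2 + w_3 = \alpha + 2\beta = \frac{1 + \beta}{2} \ge \frac{1 + \rho}{2} \ge 5\rho, \qquad 6w_3 \ge 3(\alpha + 2\beta) > v.
\]
So (B) holds, and the lemma is proved.

\bigskip

By \eqref{Q}, the difference $Q(x+y) - Q(x)$ is the sum of $\mu^2(b)$ over the pairs of positive integers with
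\begin{equation} \label{pairs}
\frac{\sqrt{x}}{b^{3/2}} < a \le \frac{\sqrt{x} + H}{b^{3/2}}.
\end{equation}
We have $\sum_{b \ge 1} \mu^2(b) b^{-3/2} = \zeta(3/2)/\zeta(3)$. So the pairs with $b < x^\rho$ contribute
\begin{equation} \label{main}
\sum_{b < x^\rho} \mu^2(b) \Bigl( \frac{H}{b^{3/2}} + O(1) \Bigr) = \frac{\zeta(3/2)}{\zeta(3)} H + O\bigl( x^\rho + H x^{-\rho/2} \bigr).
\end{equation}
Here $H x^{-\rho/2} \le x^{1/8 - 1/24} = x^{1/12} \le x^\rho$.

Split the remaining $b$ into $O(\log x)$ ranges $x^\beta \le b < 2x^\beta$ with $\beta \ge \rho$. For each range, define $\alpha$ by $2\alpha + 3\beta = 1$.

If $\alpha < \rho$, then \eqref{pairs} gives $a \le 2x^\alpha < 2x^\rho$. For given $a$, the integer $b$ lies in an interval of length
\[
\frac{(\sqrt{x} + H)^{2/3} - x^{1/3}}{a^{2/3}} \ll \frac{H}{x^{1/6}} \le 1.
\]
So all the ranges with $\alpha < \rho$ together contribute $O(x^\rho)$.

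If $\alpha \ge \rho$, put $f(t) = t^{-3/2}$. Then \eqref{pairs} implies
\[
\bigl| a - x^\alpha f(b/x^\beta) \bigr| \le H x^{-3\beta/2} = x^{\alpha - v},
\]
which is \eqref{strip} with $X = x$. The monomial $a^i b^j$ gives the function $t^{j - 3i/2}$. Two different monomials give the same function only if their weights differ by a non-zero multiple of $2\alpha + 3\beta = 1$. Thus, when $w_k < v \le 1/2$, the functions $\phi_0, \ldots, \phi_k$ are distinct powers of $t$. Their Wronskian is a non-zero Vandermonde determinant times a power of $t$, so it has no zero on $[1,2]$. By Lemma \ref{lemcheck}, Theorem \ref{thm2} applies with $C = 12$ and $\kappa = \rho$. It shows that the range contributes $O_\epsilon(x^{\rho + \epsilon/2})$.

Summing over the ranges and adding \eqref{main}, we obtain Theorem \ref{thm1}.

\section{Proofs of Corollaries \ref{cor1} and \ref{cor3}}

For Corollary \ref{cor1}, we may assume that $x$ is large. Fix $\theta_1$ with $(3-\sqrt{3})/12 < \theta_1 < \min(\theta, 1/8)$, and put
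\[
H_0 := \sqrt{x + x^{1/2+\theta}} - \sqrt{x} = \frac{x^\theta}{2} \bigl( 1 + O(x^{\theta - 1/2}) \bigr).
\]
Divide $(\sqrt{x}, \sqrt{x} + H_0]$ into equal intervals $(\sqrt{x'}, \sqrt{x'} + H]$ with $x^{\theta_1} \le H \le 2x^{\theta_1}$. For each of them, $x \le x' \le 2x$ and $H = (x')^{\theta'}$ with $\theta' = \theta_1 + O(1/\log x)$. Since $\frac{1}{12 - 24\theta_1} < \theta_1$, Theorem \ref{thm1} gives
\[
Q\bigl( (\sqrt{x'} + H)^2 \bigr) - Q(x') = \frac{\zeta(3/2)}{\zeta(3)} H \bigl( 1 + O(x^{-\delta_1}) \bigr)
\]
for some $\delta_1 > 0$ depending only on $\theta_1$. Adding these formulas proves Corollary \ref{cor1} with $\delta = \min(\delta_1, 1/2 - \theta)$.

\bigskip

For Corollary \ref{cor3}, apply Theorem \ref{thm2} with $\alpha = \beta = 1$, $v = 1 + \tau \in [3/2, 2]$ and $\kappa = 1/v$. The only non-constant monomials of weight less than $v$ are $M_1 = b$ and $M_2 = a$, and we have $W_1 = 1$ and $W_2 = f''$. Condition \eqref{Aprime} holds for $k = 1$. Condition (B) holds for $k = 2$, since $2 \ge 3/v$ and $4 \ge v$.

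\end{document}
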